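\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\operatorname*{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{The Generalized Linial-Nisan Conjecture Holds for\\ Polynomial-Size DNFs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \textit{Generalized Linial-Nisan (GLN) Conjecture} asserted that almost
$k$-wise independent distributions fool constant-depth circuits. Aaronson
\cite{gln} refuted it with circuits of depth three and polynomial size. Alekseev
et al.\ \cite{agg} later refuted it at depth two, but with quasipolynomial size.
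We show that no counterexample can have both depth two and polynomial size. In
fact, for every constant $\alpha>0$, an $\eps$-almost $m^{\alpha}$-wise
independent distribution fools every $m$-term DNF already for
$\eps=2^{-(\log\log m)^{O(1)}}$.

We also raise the advantage in both counterexamples to $1-n^{-\Omega(1)}$. Thus,
for polynomial-size circuits, the best possible advantage is $o(1)$ at depth two
and $1-o(1)$ at depth three.

As a consequence, polynomial-size DNFs have low-fat sandwiching polynomials.
\end{abstract}

\section{Introduction}

Call a distribution on $\{0,1\}^n$ \textit{$\eps$-almost $k$-wise independent} if
it gives every conjunction of at most $k$ literals its uniform probability, up to
a factor $1\pm\eps$. With a view to separating $\mathsf{BQP}$ from $\mathsf{PH}$,
Aaronson \cite{ph} conjectured that such distributions fool $\mathsf{AC}^0$ when
$\eps=n^{-\Omega(1)}$ and $k=n^{\Omega(1)}$. The following was known about this
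\textit{Generalized Linial-Nisan (GLN) Conjecture}.

\begin{enumerate}
\item[(1)] It is true when $\eps=0$, by the work of Bazzi \cite{bazzi} and
Razborov \cite{razborov} for depth two, and of Braverman \cite{braverman} for
every constant depth.
\item[(2)] It is false for polynomial-size circuits of depth three. This is the
main theorem of Aaronson \cite{gln}, who suggested that the conjecture might
survive at depth two.
\item[(3)] It is false for DNFs of quasipolynomial size. This was shown by
Alekseev, G\"o\"os, Guan, Maystre, Riazanov, Sokolov, and Yuan \cite{agg}.
\end{enumerate}

These results leave open the most basic case, that of polynomial-size DNFs. We
settle it:

\begin{quotation}
\noindent\textit{The GLN Conjecture is true for polynomial-size circuits of depth
two. Hence three is exactly the least depth of a polynomial-size counterexample.}
\end{quotation}

Our main result, Theorem \ref{main}, gives more than the conjecture asks for. Fix
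$\alpha>0$. For a suitable constant $A$, every $2^{-u^A}$-almost $m^\alpha$-wise
independent distribution fools every $m$-term DNF with error $2^{-u}$, throughout
the range $\log\log m\le u\le(\log m)^{1/A}$. So $\eps$ need not even be
polynomially small. Earlier positive results for general DNFs assume exact
independence, quasipolynomially small bias \cite{dett}, or a ``local coupling''
with the uniform distribution \cite{agg}.

\subsection{Further Implications}

Firstly, the transition between the two regimes is abrupt. The counterexamples of
\cite{gln,agg} are stated with constant advantage. Simple modifications of them
give advantage $1-n^{-\Omega(1)}$ (Theorems \ref{three} and \ref{two}). The best
advantage against a $n^{-\Omega(1)}$-almost $n^{\Omega(1)}$-wise independent
distribution is therefore as follows.
\begin{center}
\begin{tabular}{l|cc}
& size $n^{O(1)}$ & size $n^{O(\log n)}$\\\hline
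depth $2$ & $2^{-(\log n)^{\Omega(1)}}$ or less & $1-n^{-\Omega(1)}$\\
depth $3$ & $1-n^{-\Omega(1)}$ & $1-n^{-\Omega(1)}$
\end{tabular}
\end{center}
Nearly all of our work goes into the upper-left entry.

Secondly, the \textit{Low-Fat Sandwich Conjecture} of \cite{ph}, which fails at
depth three \cite{gln}, holds for polynomial-size DNFs (Corollary \ref{fat}).

\subsection{Techniques}

An almost $k$-wise independent distribution preserves the expectation of every
nonnegative $k$-junta (function of $k$ variables), up to a factor $1\pm\eps$. So
one would like to use inclusion-exclusion. The trouble is that a typical input may
satisfy polynomially many terms, and then the errors swamp the answer. We deal
with this in three steps.

\begin{enumerate}
\item[(1)] We cover the DNF by juntas, in such a way that all but a minute
fraction of inputs satisfy only \textit{polylogarithmically} many of them. The
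cover is valid on every input. This matters, since the distribution may live on a
set of negligible uniform measure.
\item[(2)] We count only those juntas whose term is not preceded by an overlapping
satisfied term. The counted terms are disjoint. After a suitable truncation, their
number is so small that a low-degree polynomial can test whether it is zero.
\item[(3)] Whether a junta is counted depends on a DNF with polynomially
\textit{fewer} terms, which we handle by induction. For polynomial size, the
induction has constant depth.
\end{enumerate}

Several ideas are borrowed. Step (1) uses fingerprints and containers in the style
of \cite{kw,bms,st}. Replacing many disjoint terms by their common core is the
sunflower method, as used in \cite{rossman,gmr}. The sparsification theorems of
\cite{gmr,lwz} reduce the total number of terms, whereas we need to bound the
number satisfied at once. Looking at the first satisfied term is central to
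\cite{bazzi,razborov}, and polynomial approximations to inclusion-exclusion go
back to \cite{ln,kls}. Deriving concentration from small influences, as in step
(2), is an idea from first-passage percolation \cite{bks,br}.

\subsection{Organization}

Section \ref{BACK} collects definitions and the four published tools that we use.
Section \ref{COVER} constructs the cover, and Section \ref{FOOL} proves the main
theorem. Section \ref{COUNTER} sharpens the counterexamples, Section \ref{FAT}
treats low-fat polynomials, and Section \ref{DISC} lists open problems.

\section{Background}\label{BACK}

Logarithms are base $2$, and $\U$ is the uniform distribution. We write $x^v$ for
$x$ with bit $v$ flipped. A \textit{term} is a conjunction of literals on distinct
variables, and its \textit{width} is their number. In set operations, a term
stands for its set of variables. A DNF $f=T_1\vee\cdots\vee T_m$ comes with an
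order on its terms. Its \textit{prefixes} are the DNFs
$f_{<j}:=T_1\vee\cdots\vee T_{j-1}$ for $1\le j\le m+1$. We say that $\D$
\textit{$\delta$-fools} $f$ if $|\E_\D[f]-\E_\U[f]|\le\delta$.

\begin{definition}[almost $k$-wise independence]
A distribution $\D$ is $(\eps,k)$-independent if
$1-\eps\le\Pr_\D[T]/\Pr_\U[T]\le1+\eps$ for every term $T$ of width at most $k$.
\end{definition}

This property survives conditioning.

\begin{lemma}\label{cond}
Let $\D$ be $(\eps,k)$-independent, with $\eps\le1/3$. Let $h\ge0$ depend only on
a set $J$ of at most $j\le k$ variables, and let $g$ be Boolean. Suppose that
every restriction of $g$ obtained by fixing $J$ is $\delta$-fooled by every
$(3\eps,k-j)$-independent distribution. Then
\[
\bigl|\E_\D[hg]-\E_\U[hg]\bigr|\le(\delta+\eps)\E_\U[h].
\]
\end{lemma}

\begin{proof}
Since $(1+\eps)/(1-\eps)\le1+3\eps$, conditioning $\D$ on an assignment $a$ to $J$
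leaves a $(3\eps,k-j)$-independent distribution. The difference to be bounded is
\[
\sum_a h(a)\Bigl[\bigl(\Pr_\D[a]-\Pr_\U[a]\bigr)\E_\D[g\mid a]
+\Pr_\U[a]\bigl(\E_\D[g\mid a]-\E_\U[g\mid a]\bigr)\Bigr],
\]
and each bracket is at most $(\eps+\delta)\Pr_\U[a]$ in absolute value.
\end{proof}

We use the following known results. The first three concern a uniformly random
point of a Boolean cube.

\begin{theorem}[Talagrand \cite{t95}; see {\cite[Section 7.7]{as}}]\label{cert}
Let $Y$ be an integer-valued function that changes by at most $1$ when a bit is
flipped. Suppose that for each integer $b\ge 0$, whenever $Y(x)\ge b$, some $bw$
or fewer bits of $x$ force $Y\ge b$. Then for integers $0\le a<b$,
\[
\Pr[Y\le a]\,\Pr[Y\ge b]\le\exp\bigl(-(b-a)^2/(4bw)\bigr).
\]
\end{theorem}

\begin{theorem}[Talagrand \cite{t94}]\label{gap}
There is an absolute constant $\kappa$ with the following property. If a real
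function $\varphi$ satisfies $\Pr[\varphi(x)\ne\varphi(x^v)]\le\tau<1$ for every
$v$, then
\[
\operatorname{Var}[\varphi]\le\frac{\kappa}{\log(1/\tau)}
\sum_v\E\bigl[(\varphi(x)-\varphi(x^v))^2\bigr].
\]
\end{theorem}

This is the $L^1$--$L^2$ inequality of \cite[Theorem 1.5]{t94}, combined with the
bound $\|\psi\|_1\le\sqrt\tau\,\|\psi\|_2$ for $\psi(x)=\varphi(x)-\varphi(x^v)$.

\begin{theorem}[Reimer \cite{reimer}]\label{reimer}
For any events $P$ and $P'$, the probability that $x$ has two disjoint sets of
bits, one forcing $P$ and the other forcing $P'$, is at most $\Pr[P]\Pr[P']$.
\end{theorem}

\begin{theorem}[\cite{kls,bcwz}]\label{poly}
For every integer $b$ and $2^{-b}\le\eta\le1/3$, there is a real polynomial $q$ of
degree $O(\sqrt{b\log(1/\eta)})$ with $q(0)=1$ and $|q(i)|\le\eta$ for
$i=1,\ldots,b$.
\end{theorem}

\section{A Sparse Cover by Juntas}\label{COVER}

In this section and the next, $L\ge1$ is a fixed integer and $w$ is an integer
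that is sufficiently large in terms of $L$. Until the proof of Theorem
\ref{main}, all DNFs have width at most $w$.

For a DNF $g$ and a set $J$ of variables, let $\nu_J(g,x)$ be the greatest length
of a list of terms of $g$, all satisfied by $x$, in which each variable outside
$J$ occurs at most once. Repeats are allowed. So $\nu_J(g,x)=\infty$ precisely
when $x$ satisfies a term contained in $J$. Call $H$ a \textit{hitting set} for
$(g,x)$ if it meets every term of $g$ that $x$ satisfies.

\begin{lemma}\label{hit}
(a) If $\nu_J(g,x)$ is finite, then $(g,x)$ has a hitting set that is disjoint
from $J$ and has size at most $w\,\nu_J(g,x)$.
(b) Every hitting set for $(g,x)$ of size less than $\nu_J(g,x)$ meets $J$.
\end{lemma}

\begin{proof}
For (a), take the variables outside $J$ of a longest list. A satisfied term that
avoided them could be appended to the list. For (b), a hitting set disjoint from
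$J$ must spend a different variable on each entry of a list.
\end{proof}

The quantity $\nu_J$ depends on all of $x$, but it can be predicted well from
$x_J$ alone.

\begin{definition}[richness]
Let $s$ be a positive even integer. We say that $x$ is $s$-rich on $J$ for $g$ if
\[
\Pr_{y\sim\U}[\nu_J(g,y)\ge s\mid y_J=x_J]\ge1/2.
\]
The triple $(g,J,s)$ misleads $x$ if either $x$ is rich and $\nu_J(g,x)\le s/2$,
or $x$ is not rich and $\nu_J(g,x)\ge2s$.
\end{definition}

Richness depends only on $x_J$, and it is preserved when terms are added to $g$.

\begin{lemma}\label{mislead}
$\Pr_{x\sim\U}[(g,J,s)\text{ misleads }x]\le2e^{-s/(16w)}$.
\end{lemma}

\begin{proof}
Fix $x_J$. If it satisfies a term contained in $J$, then $x$ is rich and
$\nu_J=\infty$, so $x$ is not misled. Otherwise, $\nu_J$ is a function of the
remaining bits to which Theorem \ref{cert} applies. Use $(a,b)=(s/2,s)$ if $x$ is
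rich, and $(a,b)=(s,2s)$ if not. In each case one of the two factors is at least
$1/2$.
\end{proof}

We can now prove the central structural fact.

\begin{lemma}[sparse cover]\label{cover}
There is a constant $c=c(L)$ such that the following holds. Let
$f=T_1\vee\cdots\vee T_m$ with $1\le m\le2^w$. Then there are Boolean functions
$b_1,\ldots,b_{m'}$, with $m\le m'\le2^{w+1}$, each depending on at most $2^{w/L}$
variables, and a set $\Ex$ with $\Pr_\U[\Ex]\le2^{-2w^2}$, such that
$S:=\sum_jb_j$ satisfies:
\begin{enumerate}
\item[(i)] $f\le S$ everywhere, and $b_j\le T_j$ everywhere for $j\le m$;
\item[(ii)] if $x\notin\Ex$ and $T_j$ is the first term that $x$ satisfies, then
$b_j(x)=1$;
\item[(iii)] if $x\notin\Ex$, then $S(x)\le w^cf(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Parameters.} Let $B:=12L$ and $\Gamma:=2^{w/(2L)}$. For $0\le i\le4L$, put
\[
\ell_i:=B^{4L+1-i},\qquad\Delta_i:=2^{w/\ell_i},\qquad
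a_i:=w\,\Delta_0\cdots\Delta_{i-1},\qquad s_{i+1}:=w^4(4w)^{4L-i}.
\]
Then $\Delta_i\le\Gamma$ and $\log(a_i+1)\le\log(2w)+2w/(B\ell_i)$. So for large
$w$,
\begin{equation}\label{subsets}
(a_i+1)^{\ell_i}\le2^{w/(4L)}.
\end{equation}

\textit{Containers.} We build ordered lists $\J^0,\J^1,\ldots$ of sets of
variables, with repeats allowed. The members of $\J^i$ will have size at most
$a_i$. Start with $\J^0:=(T_1,\ldots,T_m)$. Let $\J^i_V$ be the sublist of those
members of $\J^i$ that contain $V$. At level $i$, a set $V$ with $|V|\le\ell_i$ is
a \textit{hub} if $|\J^i_V|>\Gamma$, and is \textit{terminal} otherwise. The
\textit{container} of a hub is
\[
C(V):=\bigl\{v:\ |\J^i_{V\cup\{v\}}|\ge|\J^i_V|/\Delta_i\bigr\}.
\]
It contains $V$, and by double counting it has size at most $a_i\Delta_i$. Let
$\J^{i+1}$ list the containers of all hubs at level $i$, in any order.

By (\ref{subsets}), a member of $\J^i$ has at most $2^{w/(4L)}$ subsets of size at
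most $\ell_i$. Each hub lies in more than $\Gamma$ members. Hence
$|\J^{i+1}|\le2^{-w/(4L)}|\J^i|$. So $\J^{4L+1}$ is empty, and the lists have at
most $2^{w+1}$ members in all.

\textit{The juntas.} A member $T_j$ of $\J^0$ is \textit{active} at $x$ if $x$
satisfies it. For $i\ge1$, a member $J$ of $\J^i$ is \textit{active} at $x$ if $x$
is $s_i$-rich on $J$ for $f$. Put $g_J:=f_{<j}$ if $J$ is the member $T_j$ of
$\J^0$, and $g_J:=f$ at all higher levels. A member $J$ of $\J^i$ is
\textit{selected} at $x$ if
\begin{enumerate}
\item[(S1)] $J$ is active;
\item[(S2)] for every terminal $V\subseteq J$, the first active member of $\J^i_V$
is $J$; and
\item[(S3)] for every hub $V\subseteq J$, the input $x$ is not $s_{i+1}$-rich on
$C(V)$ for $g_J$.
\end{enumerate}
Our functions are the indicators of selection, one for each member of each list,
with $b_j$ belonging to $T_j$ for $j\le m$. Whether $J$ is selected depends only
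on $J$ and on at most $2^{w/(4L)}$ further sets of variables, each of size at most
$a_i\Gamma$. Since (\ref{subsets}) gives $a_i\le2^{w/(48L)}$, this is at most
$2^{w/L}$ variables.

Let $\Ex$ be the set of inputs misled by some $(g,J,s_i)$, where $g$ is a prefix
of $f$, $i\ge1$, and $J\in\J^i$. There are $2^{O(w)}$ such triples, and
$s_i\ge w^4$. So Lemma \ref{mislead} gives $\Pr_\U[\Ex]\le2^{-2w^2}$.

\textit{Proof of (i).} Condition (S1) gives $b_j\le T_j$. Now suppose that $\J^i$
has an active member at $x$. The first such member satisfies (S1) and (S2). If it
violates (S3), then some container is an active member of $\J^{i+1}$. When
$f(x)=1$, the list $\J^0$ has an active member, while $\J^{4L+1}$ has none. So
some member is selected.

\textit{Proof of (ii).} The first satisfied term $T_j$ satisfies (S1) and (S2).
Also $\nu_{C(V)}(f_{<j},x)=0$ for each hub $V$. As $x$ is not misled, (S3) holds.

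\textit{Proof of (iii).} Fix $x\notin\Ex$. If $f(x)=0$, then $\nu_J(f,x)=0$ for
every $J$, so nothing is active and $S(x)=0$. It remains to bound the number of
selected members at each level $i$. We claim:
\begin{quote}
$(*)$ For every hub $V$ there is a set $H_V$, disjoint from $C(V)$ and of size at
most $2ws_1$, that meets all but at most one of the selected members of $\J^i_V$.
\end{quote}

First let $i=0$. Take the largest $j^*\le m$ such that $x$ is not $s_1$-rich on
$C(V)$ for $f_{<j^*}$. It exists because $f_{<1}$ has no terms. Since $x$ is not
misled, $\nu_{C(V)}(f_{<j^*},x)<2s_1$. Let $H_V$ be the hitting set for
$(f_{<j^*},x)$ given by Lemma \ref{hit}(a). By (S3), a selected term
$T_j\supseteq V$ has $j\le j^*$. So it meets $H_V$ unless $j=j^*$.

Next let $i\ge1$. If $x$ is $s_{i+1}$-rich on $C(V)$ for $f$, then no member of
$\J^i_V$ is selected, and we take $H_V=\emptyset$. Otherwise
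$\nu_{C(V)}(f,x)<2s_{i+1}$. Lemma \ref{hit}(a) then gives a hitting set $H_V$ for
$(f,x)$, disjoint from $C(V)$, of size at most $2ws_{i+1}=s_i/2$. A selected
member $J$ is active, so $\nu_J(f,x)>s_i/2$. By Lemma \ref{hit}(b), $H_V$ meets
$J$. This proves $(*)$.

Now grow a tree from the root $V=\emptyset$. The children of a hub $V$ are the
sets $V\cup\{v\}$ with $v\in H_V$, and terminal sets are leaves. Since
$v\notin C(V)$, each step divides $|\J^i_V|$ by more than $\Delta_i$. As
$\Delta_i^{\ell_i}=2^w$, any node at depth $\ell_i$ is terminal. So the tree has
at most $(2ws_1+1)^{\ell_0}$ nodes.

Given a selected member $J$, walk down from the root through subsets of $J$ for as
long as possible. If the walk stops at a hub $V$, then $J$ is the one exception in
$(*)$. If it stops at a terminal set $V$, then $J$ is the first active member of
$\J^i_V$. Either way, the final node determines the member. Summing over the
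levels,
\[
S(x)\le(4L+1)(2ws_1+1)^{\ell_0}\le w^c.\qedhere
\]
\end{proof}

\section{Fooling DNFs}\label{FOOL}

Write $\nu(g,x):=\nu_\emptyset(g,x)$. If $g$ has no empty term, this is the
largest number of variable-disjoint terms that $x$ satisfies. We first show that
if $\nu$ is usually large, and no variable has much effect on it, then it is very
rarely zero. Theorem \ref{cert} would lose a factor of $w$ in the exponent here,
which we cannot afford.

\begin{lemma}\label{lower}
Let $g$ have no empty term, let $x$ be uniform on a subcube, and let
$Y(x):=\nu(g,x)$. Let $t$ be a positive integer with $\Pr[Y\ge t]\ge1/2$. Suppose
that flipping any one free variable changes $\min(Y,t)$ with probability at most
$\tau<1$. Then
\[
\Pr[Y=0]\le2^{-\lfloor t/\sigma\rfloor},\qquad\text{where}\quad
\sigma:=\Bigl\lceil\sqrt{8\kappa tw/\log(1/\tau)}\,\Bigr\rceil.
\]
\end{lemma}

\begin{proof}
Let $p_j:=\Pr[Y\le j]$. It suffices to show that $p_{j+\sigma}\ge2p_j$ whenever
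$0\le j\le t-\sigma$. Let $\varphi$ equal $1$ when $Y\le j$, equal $0$ when
$Y\ge j+\sigma$, and be linear in $Y$ in between. Then
\[
\operatorname{Var}[\varphi]\ge\Pr[\varphi=1]\Pr[\varphi=0]\ge p_j/2.
\]
Along an edge of the cube, $Y$ changes by at most $1$, so $\varphi$ changes by at
most $1/\sigma$. If $\varphi$ does change, then the endpoint with the larger value
of $Y$ has $Y\le j+\sigma\le t$. At such a point at most $tw$ flips can decrease
$Y$, because the flipped variable must lie in a fixed longest list. Hence
\[
\sum_v\E\bigl[(\varphi(x)-\varphi(x^v))^2\bigr]\le2tw\,p_{j+\sigma}/\sigma^2.
\]
Since $\varphi$ is a function of $\min(Y,t)$, Theorem \ref{gap} applies, and it
gives $p_j/2\le p_{j+\sigma}/4$.
\end{proof}

Call an integer $u$ \textit{admissible} if $\log^2w\le u\le w^{1/11}$. The next
lemma cuts off a DNF so that $\nu$ becomes small while the function hardly
changes.

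\begin{lemma}[truncation]\label{trunc}
Let $f$ have no empty term, let $u$ be admissible, and let $t:=u^3$. There is a
decision tree of depth at most $2^{2w/L}$, with leaves labeled by prefixes of $f$,
such that the label $g_x$ reached by $x$ satisfies:
\begin{enumerate}
\item[(i)] $\Pr_\U[f(x)=1\text{ and }g_x(x)=0]\le2^{-3u}$;
\item[(ii)] $\Pr_\U[\nu(g_x,x)\ge i(t+1)]\le2^{-i}$ for all integers $i\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $x$ and each $i\le\min(t,\nu(f,x))$, fix $i$ disjoint satisfied terms in
the shortest prefix that has so many. Let $W(x)$ be the set of all variables in
these terms, so $|W(x)|\le t^2w$. If flipping $v$ changes $\min(\nu(g,x),t)$ for
some prefix $g$, then $v\in W(x)$ or $v\in W(x^v)$.

Put $\tau:=2^{-w/L}$. At each node, the tree queries any free variable $v$ with
$\Pr_\U[v\in W(x)\mid\text{node}]\ge\tau$, and it stops if there is none. Each
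query finds a new element of $W(x)$ with conditional probability at least $\tau$.
So the expected number of queries is at most $t^2w/\tau$. Cut the tree at depth
$\lfloor2^{2w/L}\rfloor$, and label the leaves at that depth by the prefix with no
terms. By Markov's inequality, they are reached with probability at most
$2w^22^{-w/L}\le2^{-3u-1}$.

Now condition on any other leaf. Label it by the shortest prefix $g$ with
$\Pr[\nu(g,x)\ge t]\ge1/2$, or by $g=f$ if there is no such prefix. In the first
case Lemma \ref{lower} applies, with $2\tau$ in place of $\tau$. It has
$\sigma=O(\sqrt{tL})$, so $\lfloor t/\sigma\rfloor\ge3u+1$ and
$\Pr[g(x)=0]\le2^{-3u-1}$. In the second case nothing is lost. This proves (i).

Deleting one term lowers $\nu$ by at most $1$. So in both cases
$\Pr[\nu(g,x)\ge t+1]\le1/2$. If $\nu\ge i(t+1)$, then disjoint sets of bits force
$\nu\ge(i-1)(t+1)$ and $\nu\ge t+1$. Theorem \ref{reimer} and induction on $i$ now
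give (ii).
\end{proof}

Let $F(m,u,\eps,k)$ be the following statement: \textit{every
$(\eps,k)$-independent distribution, on any number of variables, $2^{-u}$-fools
every DNF that has at most $m$ terms and width at most $w$.} The inductive step
trades accuracy for a polynomial decrease in size.

\begin{lemma}\label{step}
Let $m\le2^w$ and $k\ge0$, let $u$ be admissible, and let $\eps\le2^{-u^{11}}$.
Then
\[
F\bigl(m2^{-w/(2L)},\,u^{11},\,9\eps,\,k\bigr)\quad\text{implies}\quad
F\bigl(m,\,u,\,\eps,\,k+2^{3w/L}\bigr).
\]
\end{lemma}

\begin{proof}
At most $w2^{w/L}$ variables occur in more than $m2^{-w/L}$ terms. Apply Lemma
\ref{cond} to these variables, with $h=1$. It then suffices to show that $\D$
fools $f$ with error $2^{-u-1}$, assuming that
\begin{itemize}
\item every variable occurs in at most $m2^{-w/L}$ terms of $f$, and
\item $\D$ is $(3\eps,\,k+2^{3w/L-1})$-independent.
\end{itemize}
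We may also assume that $f$ is not constant, and so has no empty term. Take $b_j$,
$S$, and $\Ex$ from Lemma \ref{cover}, and take $g_x$ from Lemma \ref{trunc}.
Since $u\ge\log^2w$, we have $S\le2^uf$ outside $\Ex$.

\textit{The sandwich.} Let $N(x)$ be the number of terms $T_j$ of $g_x$ such that
$b_j(x)=1$ and $x$ satisfies no earlier term that shares a variable with $T_j$.
The counted terms are satisfied and pairwise disjoint. Hence
\[
N(x)\le\nu(g_x,x),\qquad N(x)\le S(x),\qquad N(x)=0\text{ whenever }f(x)=0.
\]
By Lemma \ref{cover}(ii), $N(x)\ge1$ whenever $x\notin\Ex$ and $g_x(x)=1$.

Take $q$ from Theorem \ref{poly}, with $b=u^{15}$ and $\eta=2^{-2u}$. It has
degree $O(u^8)$, so $q^2$ has degree at most $d:=u^9$. Note that $d+1\le w$. Write
\[
q(z)^2=\sum_{i=0}^dc_i\binom zi.
\]
Here $c_i$ is the $i$th finite difference of $q^2$ at $0$. Since $0\le q^2\le1$ on
$\{0,\ldots,d\}$, we have $|c_i|\le2^i$. In particular $q(z)^2\le(1+2z)^d$ for
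integers $z\ge0$. Let $Q(x):=q(N(x))^2$. Then for every $x$,
\begin{equation}\label{sandwich}
1-Q\ \le\ f\ \le\ 1-Q+SQ.
\end{equation}
Indeed, if $f(x)=0$ then $Q(x)=1$, and if $f(x)=1$ then $S(x)\ge1$ and $Q(x)\ge0$.

\textit{The gap is small under $\U$.} We split according to the value of $N$.
Lemma \ref{trunc} gives
\[
\E_\U[fQ]\le\bigl(2^{-3u}+\Pr_\U[\Ex]\bigr)+2^{-4u}
+\sum_{z>u^{15}}(1+2z)^d\,2^{-\lfloor z/(u^3+1)\rfloor}.
\]
For $z>u^{15}$ we have $d\log(1+2z)\le z/(4u^3)$. So each summand is at most
$2^{1-z/(4u^3)}$, and the sum is at most $2^{-4u}$. Hence
$\E_\U[fQ]\le2^{1-3u}$.

On $\Ex$ we use the crude bound $SQ\le(1+2S)^{d+1}\le2^{(w+3)w}$. Altogether,
\begin{equation}\label{ugap}
\E_\U[SQ]\le2^u\cdot2^{1-3u}+2^{(w+3)w-2w^2}\le2^{-u-3}.
\end{equation}
The same crude bound gives
\begin{equation}\label{mass}
\E_\U\bigl[(1+2S)^{d+1}\bigr]\le(1+2^{u+1})^{d+1}+1\le2^{2u^{10}}.
\end{equation}

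\textit{The sandwich is fooled by $\D$.} For a set $I$ of term indices, let $f_I$
be the OR of all terms that precede, and share a variable with, some $T_j$ with
$j\in I$. If $|I|\le d$, then $f_I$ has at most
$dwm2^{-w/L}\le m2^{-w/(2L)}$ terms. By the definition of $N$,
\[
\binom Ni=\sum_\lambda\sum_I\mathbf 1_\lambda\cdot\prod_{j\in I}b_j\cdot(1-f_I).
\]
Here $\lambda$ ranges over the leaves of the decision tree, and $I$ over the
$i$-element sets of indices of terms in the label of $\lambda$.

Substitute this into $Q$ and $SQ$, and expand $S=\sum_jb_j$. Both functions become
sums of expressions $\pm h\cdot(1-f_I)$. Each $h$ is nonnegative and depends on at
most
\[
2^{2w/L}+(d+1)2^{w/L}\le2^{3w/L-1}
\]
variables. The sum of all the functions $h$ in both expansions is at most
\[
(1+S)\sum_{i=0}^d2^i\binom Si\le(1+2S)^{d+1}.
\]
Every restriction of $f_I$ is covered by the hypothesis of the lemma. So by Lemma
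\ref{cond}, the expectations of $h\cdot(1-f_I)$ under $\D$ and $\U$ differ by at
most $(2^{-u^{11}}+3\eps)\E_\U[h]$. Summing and using (\ref{mass}),
\begin{equation}\label{dgap}
\bigl|\E_\D[Q]-\E_\U[Q]\bigr|+\bigl|\E_\D[SQ]-\E_\U[SQ]\bigr|
\le4\cdot2^{-u^{11}}\cdot2^{2u^{10}}\le2^{-u-3}.
\end{equation}
By (\ref{sandwich}), (\ref{ugap}), and (\ref{dgap}), we have
$|\E_\D[f]-\E_\U[f]|\le2^{-u-2}$.
\end{proof}

A constant number of applications of Lemma \ref{step} now yields the main result.

\begin{theorem}\label{main}
For every $\alpha>0$ there is a constant $A$ such that the following holds for all
sufficiently large $m$. Let $\log\log m\le u\le(\log m)^{1/A}$. Then every
$(2^{-u^A},m^\alpha)$-independent distribution $2^{-u}$-fools every DNF with at
most $m$ terms.

In particular, every $n^{-\Omega(1)}$-almost $n^{\Omega(1)}$-wise independent
distribution on $\{0,1\}^n$ fools every depth-two circuit of size $n^{O(1)}$, with
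error $2^{-(\log n)^{\Omega(1)}}$.
\end{theorem}

\begin{proof}
Set $w:=\lceil2\log m\rceil$, $L:=\lceil13/\alpha\rceil$, $r:=2L+1$, and
$A:=4(11^r+1)$. Let $\eps:=2^{-u^A}$ and $u_0:=\lceil u\rceil^3$, so that
$\log^2w\le u_0\le u^4$. For $0\le i\le r$, put
\[
m_i:=2^{w-iw/(2L)},\qquad u_i:=u_0^{11^i},\qquad\eps_i:=9^i\eps,\qquad
k_i:=(r-i)2^{3w/L}.
\]
We have $u_0u_r\le u^A\le w$. So for each $i<r$, the integer $u_i$ is admissible
and $\eps_i\le2^{-u_{i+1}}$. The statement $F(m_r,u_r,\eps_r,k_r)$ is trivial,
since $m_r<1$. Applying Lemma \ref{step} $r$ times gives $F(2^w,u_0,\eps,k_0)$.
Also, $k_0$ and $w$ are at most $m^\alpha$.

Now take any DNF with at most $m$ terms, and delete the terms of width more than
$w$. Each of them implies a term of width $w$, and so has probability at most
$2^{1-w}$ under either distribution. The deletion thus lowers each acceptance
probability by at most $2/m$. The total error is at most $2^{-u_0}+2/m\le2^{-u}$.

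For the last statement, consider size $m=n^a$ and an
$(n^{-\beta},n^\beta)$-independent distribution, where $0<\beta\le1\le a$. Take
$\alpha=\beta/a$ and $u=(\beta\log n)^{1/A}$. CNFs are handled by negation.
\end{proof}

\section{Sharper Counterexamples}\label{COUNTER}

Theorem \ref{main} fails as badly as possible if either the depth or the size is
relaxed. For depth three, it is enough to lengthen the input in Aaronson's
surjectivity example \cite{gln}. This keeps all of his parameters and improves the
advantage.

\begin{theorem}\label{three}
For infinitely many $n$, there is a depth-three circuit of size $O(n^2)$ and
bottom fanin $O(\log n)$ that distinguishes $\U$ from a distribution $\D$ with
advantage $1-O(\log^2n/n)$. Here $\D$ is $(2k/M,k)$-independent for all
$k\le M/2$, where $M=\Theta(n/\log^2n)$.
\end{theorem}

\begin{proof}
Let $M=2^\ell$, and read the input as $2M\ell$ symbols from $[M]$, so that
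$n=2M\ell^2$. The circuit checks that every symbol occurs, which is an AND of ORs
of width-$\ell$ terms. Under $\U$, it rejects with probability at most
$Me^{-2\ell}\le1/M$.

To sample $\D$, choose $y\in[M]$ uniformly, and then choose the symbols
independently and uniformly from $[M]\setminus\{y\}$. The circuit always rejects.
For an assignment to at most $k$ symbols, the ratio of its probabilities under
$\D$ and $\U$ lies between $1-k/M$ and $(1-1/M)^{-k}\le1+2k/M$. Every term of
width at most $k$ is a disjoint union of such assignments.
\end{proof}

For depth two, we use the idea of Alekseev et al.\ \cite{agg}: a monotone address
function whose address bits are computed by Tribes. To amplify the advantage, we
store a long key at each address, and we allow every typical address weight.

\begin{theorem}\label{two}
For infinitely many $n$, there is a monotone DNF of width $O(\log^2n)$ and size
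$n^{O(\log n)}$ that distinguishes $\U$ from an $(n^{-1/9},n^{1/9})$-independent
distribution with advantage $1-n^{-\Omega(1)}$.
\end{theorem}

\begin{proof}
Let $\ell$ be a large multiple of $10$. The first part $z$ of the input has $\ell$
blocks, each made of $2^\ell$ groups of $\ell$ bits. A block is \textit{on} if one
of its groups is all ones. Let $O(z)\subseteq[\ell]$ be the set of blocks that are
on, and let
\[
\mathcal R:=\{R\subseteq[\ell]:\ 0.627\ell\le|R|\le0.637\ell\}.
\]
Under $\U$, the blocks are on independently, with probability tending to
$1-1/e=0.632\ldots$. So $\Pr[O(z)\notin\mathcal R]\le2^{-\Omega(\ell)}$.

The second part of the input holds a key $y_R$ of $\ell/10$ bits for each
$R\in\mathcal R$. Thus $2^\ell\le n\le2^{9\ell/8}$. Let $f$ accept if some
$R\in\mathcal R$ with $R\subseteq O(z)$ has an all-ones key. This is a monotone
DNF of width at most $\ell^2+\ell/10$, with at most $2^{\ell+\ell^2}$ terms.

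A set in $\mathcal R$ has at most $\sum_{j\le\ell/100}\binom\ell j\le2^{0.09\ell}$
subsets in $\mathcal R$. Hence
$\Pr_\U[f]\le2^{-\Omega(\ell)}+2^{0.09\ell-0.1\ell}$. To sample $\D$, draw a
uniform input and, if $O(z)\in\mathcal R$, overwrite $y_{O(z)}$ with ones. Then
$\Pr_\D[f]\ge1-2^{-\Omega(\ell)}$.

Finally, let $T=T_z\wedge T_y$ be a term of width at most $k:=2^{\ell/8}$, split
into its two parts. Conditioned on $T_z$, the blocks remain independent, and each
is off with probability at most $(1-2^{-\ell})^{2^\ell-k}\le1/2$. So
$\Pr[O(z)=R\mid T_z]\le2^{-0.36\ell}$ for every $R\in\mathcal R$. Given $z$, the
ratio $\Pr_\D[T_y\mid z]/\Pr_\U[T_y]$ lies in $[0,2^{\ell/10}]$. It equals $1$
unless $O(z)$ is one of the at most $k$ sets whose keys $T_y$ reads. Since $z$ is
uniform under $\D$,
\[
\left|\frac{\Pr_\D[T]}{\Pr_\U[T]}-1\right|\le k\,2^{\ell/10}\,2^{-0.36\ell}
\le2^{-\ell/8}.\qedhere
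\]
\end{proof}

\section{Implications for Low-Fat Polynomials}\label{FAT}

Following \cite{ph}, the \textit{fat content} of a polynomial $p$ is the least
value of $\sum_T|\gamma_T|2^{-|T|}$ over all ways of writing $p=\sum_T\gamma_TT$
as a combination of terms. The duality between fooling and sandwiching
\cite{bazzi,ph} gives the following.

\begin{corollary}\label{fat}
For every $\alpha>0$ there is a constant $A$ such that, for large $m$, every DNF
$f$ with at most $m$ terms has polynomials $p_-\le f\le p_+$ of degree at most
$m^\alpha$ and fat content at most $2^{(\log\log m)^A}$, with
$\E_\U[p_+-p_-]\le2/\log m$.
\end{corollary}

\begin{proof}
Use Theorem \ref{main} with $u=\log\log m$, and put $\eps:=2^{-u^A}$ and
$\delta:=2^{-u}$. Consider the linear program that maximizes $\E_\D[f]$ over
$(\eps,m^\alpha)$-independent distributions $\D$. Its value is at most
$\E_\U[f]+\delta$. By duality, there is a polynomial
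$p_+=\gamma_0+\sum_T\gamma_TT\ge f$, with $T$ ranging over nonempty terms of width
at most $m^\alpha$, such that
\[
\E_\U[p_+-f]+\eps\sum_T|\gamma_T|2^{-|T|}\le\delta.
\]
Both summands are nonnegative, so each is at most $\delta$. It follows that
$|\gamma_0|\le2+\delta/\eps$, and that $p_+$ has fat content at most
$2+2\delta/\eps$. The same argument for $1-f$ gives $p_-$, with fat content at
most $3+2\delta/\eps\le1/\eps$.
\end{proof}

Letting $\alpha$ tend slowly to $0$ makes both the degree and the fat content
$n^{o(1)}$ when $m=n^{O(1)}$. This is the Low-Fat Sandwich Conjecture for
polynomial-size DNFs.

\section{Discussion}\label{DISC}

The oracle separation that motivated the GLN Conjecture has since been proved by
Raz and Tal \cite{rt}, by other means. What remained was to understand when
approximate local statistics determine the behavior of a circuit. For polynomial
size, they do so at depth two and not at depth three. The parameter that governs
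our proof is $L\approx\log m/\log k$. It is constant for polynomial size, and it
is of order $\log n$ in Theorem \ref{two}. We leave three problems.

\begin{enumerate}
\item[(1)] At what size does the depth-two conjecture first fail? Our results
place the threshold above every polynomial and at most $n^{O(\log n)}$. We suspect
that the upper end is correct, but our exponent $A$ grows exponentially with $L$,
so the present proof falls well short of this.
\item[(2)] Can $\eps$ in Theorem \ref{main} be taken to depend only on $\alpha$
and the desired error, and not on $m$?
\item[(3)] Can the error be made polynomially small when $\eps$ is polynomially
small?
\end{enumerate}

\end{document}
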